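# Stability and formation of Bose polarons in one dimension at arbitrary repulsive coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a mobile impurity in a one-dimensional Bose condensate, started near a stable stationary polaron, relaxes to a stationary polaron. We use the nonlinear mean-field theory, which retains the deformation of the condensate and the recoil of the impurity. The stationary states form a curve labelled by an angle $\beta$, with momentum $P(\beta)$. For every impurity mass and repulsive coupling, a state is asymptotically stable if $\partial_\beta P>0$ and nonlinearly unstable if $\partial_\beta P<0$. The proof allows a time-dependent coupling. If the coupling is turned on over a long time $T$ along stable states, a bare impurity evolves into a polaron, however strong the final interaction. The final velocity differs from the adiabatic value by $O(1/T)$, although the spectrum is gapless, and the excess energy is exactly of order $1/T$. The central step is an explicit calculation showing that the polaron has no bound Bogoliubov mode.

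## 1. Introduction

An impurity moving through a Bose gas deforms its surroundings, and the two travel together as a quasiparticle, the Bose polaron. In one dimension this motion can be followed in cold-atom experiments [1]. At strong coupling the deformation is large, so it has to be treated nonlinearly.

The stationary mean-field states go back to Hakim [2]. Their periodic energy-momentum relation, and its multivaluedness for heavy impurities, are discussed in [3,4]. Knowledge of the formation process comes from simulations [5–7] and from an effective low-energy theory [3]. Will and Fleischhauer [6] observed local relaxation to both of Hakim's branches. For a slow turn-on they found a small offset from the adiabatic velocity, even after extrapolating to infinite switching time, and attributed it to the missing gap. Majumdar and Petković [7] charted further regimes, including damped oscillations of the impurity within its cloud. Which stationary states actually attract the dynamics? Can an internal oscillation survive forever? Does the adiabatic limit exist?

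To our knowledge, existing theorems do not settle these questions. Asymptotic stability is known for dark solitons without an impurity [8,9], and for a particle coupled to a linear wave field in three dimensions [10]. For an obstacle at rest or at prescribed speed, rigorous work concerns existence and orbital stability; see [11], [12], and the work of Mariş and of Antonelli and Caliaro discussed in [12].

Here we answer the three questions for a recoiling impurity near its stationary states, including slow evolution from the bare impurity to arbitrary coupling. We borrow the index argument behind slope criteria [13], the factorization of the operator linearized about a dark soliton [14], and the idea of pairing a virial inequality with an estimate in frequency space [15]. The new steps are the exclusion of bound modes at all parameter values, and a decay estimate that needs no other spectral information and tolerates a slow change of the coupling by any finite amount.

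## 2. Energy-momentum relation of the mean-field polaron

### 2.1. Model

Let $m$ and $M$ be the boson and impurity masses, $\tilde m$ the reduced mass, $n$ the density, and $g$, $g_{\rm IB}$ the couplings. Set $\hbar=1$ and $\tilde c=\sqrt{gn/\tilde m}$. We measure time in units of $1/gn$, velocity in $\tilde c$, momentum in $n$, and the field in $\sqrt n\,e^{-ignt}$. In the impurity frame, on the infinite line, the equation of [6] becomes

$$i\partial_t\psi=-\tfrac12\psi''+iv(t)\psi'+(|\psi|^2-1)\psi+G(t)\delta(x)\psi. \tag{1}$$

The parameters are $G=g_{\rm IB}/\tilde c\ge0$, assumed $C^1$ in time, and $\mu=M\tilde c/n>0$. A state is a pair $(\psi,v)$ of finite energy

$$E=\tfrac12\mu v^2+\tfrac12\int\big[|\psi'|^2+(|\psi|^2-1)^2\big]dx+G|\psi(0)|^2 .$$

The impurity velocity $v(t)$ is the continuous function that conserves the total momentum

$$p=\mu v+\lim_{R\to\infty}\Big[\int_{-R}^R{\rm Im}(\bar\psi\psi')\,dx-\arg\psi(R)+\arg\psi(-R)\Big]\pmod{2\pi}. \tag{2}$$

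This is the untwisted momentum of [16]. For $\psi-1\in H^1$ it reduces to the expression used in [6]. Appendix A shows that solutions are global and unique, and that $\dot E=\dot G|\psi(0)|^2$. We compare states using the distance

$$d^2=(v_1-v_2)^2+|\psi_1(0)-\psi_2(0)|^2+\|\psi_1'-\psi_2'\|_2^2+\big\||\psi_1|^2-|\psi_2|^2\big\|_2^2 .$$

### 2.2. Stationary states

A single angle describes both of Hakim's branches. Let $\alpha=(G,\beta)$, $s=\sin\beta$ and $c=\cos\beta$, with $(G,c)\ne(0,0)$. Define

$$\Gamma=\sqrt{G^2+4c^2},\quad r=\frac{2c}{G+\Gamma},\quad a=rs,\quad y_0=rc,\quad b=\sqrt{1-a^2},\quad w=1-r^2 .$$

Then $|a|<1$, $0\le y_0\le b$, $\Gamma=G+2y_0$ and $Gr=wc$. Let $y$ solve $y'=b^2-y^2$ with $y(0)=y_0$, and put

$$\psi_\alpha(x)=e^{-i\beta}\big(y(x)+ia\big),\qquad \psi_\alpha(-x)=\overline{\psi_\alpha(x)}\qquad(x\ge0).$$

This is a stationary solution of (1) with $v=a$ and $\psi_\alpha(0)=r$. The relation $Gr=wc$ is the jump condition at the impurity. The momentum and energy are

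$$P(\alpha)=\mu a+2(\beta-\arcsin a)-2a(b-y_0),$$
$$E(\alpha)=\tfrac12\mu a^2+Gr^2+\tfrac43b^3-2b^2y_0+\tfrac23y_0^3 .$$

Increasing $\beta$ by $\pi$ reproduces the state up to sign and increases $P$ by $2\pi$. Writing $\beta$-derivatives as subscripts, we find

$${\rm d}E=a\,{\rm d}P+r^2{\rm d}G,\qquad a_\beta=y_0-ws^2/\Gamma, \tag{3}$$
$$P_\beta=\big[\mu-4(b-y_0)\big]a_\beta+2w=\mu a_\beta+2(b-y_0)^2+4(b-y_0)ws^2/\Gamma. \tag{4}$$

The second form shows that $P_\beta>0$ on the shallow branch, $a_\beta\ge0$. On the deep branch, $a_\beta<0$, the first form and $a_\beta\ge-w/\Gamma$ give

$$\mu<2G+4b\quad\Longrightarrow\quad P_\beta>0. \tag{5}$$

## 3. Formation of the polaron

### 3.1. Stable and unstable states

Consider a solution of momentum $p$ and a continuous curve $\alpha_0(t)=(G(t),\beta_0(t))$ with $P(\alpha_0(t))=p$. Let $d_0(t)$ be the distance of the solution from $(e^{i\theta}\psi_{\alpha_0(t)},a(\alpha_0(t)))$, minimized over $\theta$.

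**Theorem 1.** Fix $\mu>0$, $V>0$ and a compact parameter set $\mathcal K$ on which $P_\beta>0$. There are $\eta_0,C>0$ with the following property. Suppose that $\alpha_0(t)\in\mathcal K$ for all $t\ge0$, that $\int_0^\infty|\dot G|\,dt\le V$, and that

$$\eta^2:=d_0(0)^2+\int_0^\infty\dot G^2dt\le\eta_0^2 .$$

Then $d_0(t)\le C\eta$ for all $t\ge 0$. Moreover, there are a phase $\theta(t)$ and parameters $\alpha_\infty=(G(\infty),\beta_\infty)$ such that, as $t\to\infty$,

$$v(t)\to a(\alpha_\infty),\qquad e^{-i\theta(t)}\psi(t)\to\psi_{\alpha_\infty}\ \text{ uniformly on bounded intervals},$$

and $|\beta_\infty-\beta_0(\infty)|\le C\eta^2$.

For constant $G$ this is asymptotic stability under all small finite-energy perturbations. A perturbation that changes $p$ is accommodated by shifting $\beta_0$. The sign condition cannot be dropped.

**Theorem 2.** Let $G$ be constant and $P_\beta(\alpha_0)<0$. There is $\delta_0>0$ such that some solutions with the same momentum and arbitrarily small $d_0(0)$ reach $d_0(t)>\delta_0$.

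The deep branch is numerically unstable at prescribed obstacle velocity [2], so recoil can reverse its stability. For example, the black-soliton polaron $\beta=\pi/2$ has $P_\beta=(4+2G-\mu)/G$. It is asymptotically stable for $\mu<4+2G$ and unstable for $\mu>4+2G$.

The main simulations of [6] have $G=1/\sqrt2$, with $\mu=\sqrt{1.2}$ or $\sqrt{11}$. Since $|a|\le|sc|/G\le1/\sqrt2$, condition (5) holds for every $\beta$. Both branches are therefore asymptotically stable throughout, consistent with their appearance as final states there.

### 3.2. Slow turn-on

Start from $\psi=1$ and $|v(0)|=|v_0|<1$. This is the stationary state $\alpha=(0,\arcsin v_0)$, for which $P_\beta=\mu c>0$. Take the protocol $G(t)=G_f\tanh(t/T)$ of [6], with $G_f>0$.

**Corollary.** Assume that this root of $P(G,\beta)=\mu v_0$ continues over $0\le G\le G_f$ with $P_\beta>0$, and let $v_{\rm ad}$ be its velocity at $G_f$. Then for large $T$ the solution converges to a polaron in the sense of Theorem 1, and

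$$|v(\infty)-v_{\rm ad}|\le\frac CT,\qquad \frac1{CT}\le\sup_t\big[E(t)-E(\alpha_0(t))\big]\le\frac CT. \tag{6}$$

The assumption holds for every $G_f$ if $\mu\le4\sqrt{1-v_0^2}$.

*Proof.* We have $\eta^2=2G_f^2/3T$, and Section 4.5 shows that the excess energy is comparable to $d_0^2$. This gives the upper bounds. The lower bound is derived in Appendix C.

For the last claim take $v_0\ge0$ and $G>0$. Since $P(G,0)=0\le\mu v_0\le2<P(G,\pi/2)$, there is a root in $[0,\pi/2)$. On this interval (4) gives $P\ge\mu a$. Every root therefore has $a\le v_0$, and so $P_\beta>0$ by (5). Hence the root is unique and smooth in $G$. By uniqueness it joins the branch that the implicit function theorem provides at $G=0$. ∎

For $\mu=\sqrt{1.2}$ this covers all $|v_0|\le0.96$ and all coupling strengths. Thus gaplessness produces no residual velocity offset in equation (1) as $T\to\infty$.

### 3.3. Sudden turn-on

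Theorem 1 covers a small jump of $G$ from any stable polaron. In particular, a bare subsonic impurity quenched to small $G$ has $d_0(0)=O(G)$ and forms a polaron. Integrating (4) gives $P-\mu a=O(G^2)$, so $v(\infty)=v_0+O(G^2)$.

## 4. Fluctuations around the polaron

We now prove the theorems. Throughout, $\alpha$ ranges over a compact set on which $P_\beta\neq0$, and constants are uniform on that set.

### 4.1. Expansion of energy and momentum

Let $\omega(x)=\psi_\alpha(\pm\infty)$ for $\pm x>0$, and let $\tilde\psi=\psi_\alpha-\omega$. On each half-line, $\tilde\psi$ and its derivatives in $x$ and $\alpha$ are $O(e^{-b_0|x|})$, where $b_0=\min b$. For a state at small distance $d$ from $(e^{i\theta}\psi_\alpha,a)$ write

$$\psi=e^{i\theta}(\psi_\alpha+\varepsilon),\qquad v=a+\nu,\qquad U=(\varepsilon,\nu),\qquad z=e^{i\theta}(\omega+\varepsilon).$$

The field $z$ represents the radiation. On $x\ne0$ define

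$$e=|z'|^2+(|z|^2-1)^2,\qquad q=(|z|^2-1)\,{\rm Im}(z'/z).$$

The perturbation near the impurity is measured by

$$N^2=\nu^2+|\varepsilon(0)|^2+\int e^{-b_0|x|}|\varepsilon|^2dx.$$

We have $|\varepsilon(x)|\le(1+|x|^{1/2})d$ and $|\psi|^2-|\psi_\alpha|^2=|z|^2-1+2{\rm Re}(\bar\varepsilon\tilde\psi)$. Hence $d^2$ is comparable to $N^2+\int e$. The Sobolev inequality gives $\||z|-1\|_\infty\le Cd$. So $\varepsilon$ is bounded, and $z$ has no zeros even if $\psi_\alpha$ does.

Set $\Xi={\rm Im}(\bar\omega\varepsilon)-\arg(1+\bar\omega\varepsilon)$, with the argument small at $0^\pm$. Then $q={\rm Im}(\bar\varepsilon\varepsilon')+\Xi'$ on each half-line, and $[\Xi]:=\Xi(0^+)-\Xi(0^-)=O(|\varepsilon(0)|^2)$. Integrating by parts in (2) gives

$$p=P(\alpha)+\ell_\alpha(U)+\int q+[\Xi],\qquad \ell_\alpha(U)=\mu\nu+2\,{\rm Im}\int\bar\varepsilon\psi_\alpha' . \tag{7}$$

In $S:=E-E(\alpha)-a\,(p-P(\alpha))$ the linear terms cancel by stationarity. This leaves

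$$S=\tfrac12\mu\nu^2+G|\varepsilon(0)|^2-a[\Xi]+\int\Big[\tfrac12|\varepsilon'|^2+\tfrac12(|\psi|^2-|\psi_\alpha|^2)^2+(|\psi_\alpha|^2-1)|\varepsilon|^2-aq\Big]. \tag{8}$$

Thus $S=\int(\frac12e-aq)+O(Nd)$. Because $|q|\le\frac12(1+Cd)e$ and $|a|<1$,

$$C^{-1}d^2-CN^2\le S\le Cd^2. \tag{9}$$

If $\theta$ and $\alpha$ depend on time, equation (1) becomes

$$\partial_t\varepsilon=\mathcal L_\alpha(U,\dot\theta)+\nu\varepsilon'-i\dot\theta\varepsilon+O(|\varepsilon|^2)-\dot\alpha\cdot\partial_\alpha\psi_\alpha, \tag{10}$$

where $\mathcal L_\alpha(U,\sigma)=-i(L\varepsilon+i\nu\psi_\alpha'+\sigma\psi_\alpha)$ and

$$L\varepsilon=-\tfrac12\varepsilon''+ia\varepsilon'+(|\psi_\alpha|^2-1)\varepsilon+2{\rm Re}(\bar\psi_\alpha\varepsilon)\psi_\alpha+G\delta(x)\varepsilon .$$

The linear energy space $X$ consists of all $U$ with $\varepsilon'\in L^2$ and ${\rm Re}(\bar\psi_\alpha\varepsilon)\in L^2$. Its norm is the sum of these two norms and $|\varepsilon(0)|+|\nu|$. Compactly supported $\varepsilon$ are dense, by a cutoff and Hardy's inequality.

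The space $X$ contains the phase mode $U_\theta=(i\psi_\alpha,0)$ and the tangent $U_\beta=(\partial_\beta\psi_\alpha,a_\beta)$. Both satisfy $\mathcal L_\alpha(U,0)=0$. By (7), $\ell_\alpha(U_\theta)=0$ and $\ell_\alpha(U_\beta)=P_\beta$.

### 4.2. Absence of bound Bogoliubov modes

When discussing frequencies we regard $\mathcal L_\alpha$ and $\ell_\alpha$ as real-linear maps of $({\rm Re}\,\varepsilon,{\rm Im}\,\varepsilon,\nu,\sigma)$, and we complexify these four components.

**Lemma 1.** Let $\lambda\in i\mathbb R$. If $U\in X$ satisfies $\lambda\varepsilon=\mathcal L_\alpha(U,\sigma)$ for some $\sigma$, and $\ell_\alpha(U)=0$, then $U$ is a multiple of $U_\theta$.

*Proof.* By periodicity take $|\beta|\le\pi/2$, so that $r\ge0$. For $x\ge0$ define $f_\pm,h_\pm$ by

$${\rm Re}\,\varepsilon(\pm x)=cf_\pm+sh_\pm,\qquad \pm{\rm Im}\,\varepsilon(\pm x)=ch_\pm-sf_\pm .$$

Let $\varepsilon_1={\rm Re}\,\varepsilon(0)$, $\varepsilon_2={\rm Im}\,\varepsilon(0)$ and $D_\pm=f_\pm'+2yf_\pm+2ah_\pm$. Then $D_\pm\in L^2$. Suppressing the subscripts, the equations for $x>0$ are

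$$\pm2\lambda h=D'-2yD-2\sigma y,\qquad \pm2\lambda f=2aD-h''-2y'h+2\nu y'+2\sigma a. \tag{11}$$

At the origin $\varepsilon$ is continuous and $\varepsilon'$ jumps by $2G\varepsilon(0)$. The constraint reads $\mu\nu=2\sum_\pm\int_0^\infty y'h_\pm$.

*Zero frequency.* Since $D\in L^2$ and $y\to b>0$, the first equation forces $\sigma=0$ and then $D=0$. The second gives $h_\pm=\nu+k_\pm y$ with constants $k_\pm$, because the other homogeneous solution grows linearly.

Suppose $k_+=k_-=0$. Since $f_\pm'(0)=-2r\varepsilon_1$, the jump condition gives $\Gamma\varepsilon_1=G\varepsilon_2=0$. Continuity gives $\nu=\pm c\,\varepsilon_2$ for both signs. Hence $\nu=\varepsilon_1=\varepsilon_2=0$, and $D=0$ implies $U=0$. The solution space is therefore at most two-dimensional, so it is spanned by $U_\theta$ and $U_\beta$. The constraint removes $U_\beta$.

*Nonzero frequency.* By complex conjugation assume ${\rm Im}\,\lambda>0$. Adding $(\sigma/\lambda)U_\theta$ to $U$ removes $\sigma$. From $y'=b^2-y^2$ one obtains $(\partial+2y)y'=0$ and the factorization (compare [14])

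$$(\partial+2y)(\partial^2+2y')(\partial-2y)=\partial^4-4b^2\partial^2 .$$

Apply $\partial+2y$ to the second equation of (11) and use the first. The result has constant coefficients:

$$D''''-4b^2D''\mp8a\lambda D'+4\lambda^2D=0 .$$

For $D=e^{i\xi x}$ this is a real, strictly convex quartic in $\xi$ that is negative at $\xi=0$. It has two simple real roots and one nonreal conjugate pair. So $D_+\propto e^{-\kappa x}$ and $D_-\propto e^{-\bar\kappa x}$, for a unique $\kappa=k+il$ with $k>0$. In terms of $J=2\lambda/\kappa$, the characteristic equation is

$$(J+2a)^2+\kappa^2=4. \tag{12}$$

Put $K=\kappa+2y$. Equation (12) implies

$$\kappa K-2y'=\tfrac12(K^2-J^2)-2aJ. \tag{13}$$

Writing $D_+=2\kappa J^2B_+e^{-\kappa x}$, we recover from (11)

$$h_+=-2B_+KJe^{-\kappa x},\qquad f_+=\tilde f_++\frac\nu\lambda y',\qquad \tilde f_+=B_+(K^2-J^2)e^{-\kappa x}.$$

On the left the same formulas hold with $B_-,\bar\kappa,\bar K,\bar J$ and $-\nu/\lambda$.

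Let $Y_\pm=c\tilde f_\pm+sh_\pm$ and $Z_\pm=ch_\pm-s\tilde f_\pm$. From here on all functions are evaluated at $x=0$. We use two matching conditions: the continuity of ${\rm Im}\,\varepsilon$ and the jump of ${\rm Re}\,\varepsilon'$. The recoil terms $\pm\nu y'/\lambda$ cancel from both, giving

$$Z_++Z_-=0,\qquad (GY_+-Y_+')+(GY_--Y_-')=0. \tag{14}$$

To analyse (14), write $J=i\tau\bar\kappa$ with $\tau=2|\lambda|/|\kappa|^2>0$, and let $u=2a/(1+\tau^2)$. The imaginary and real parts of (12) give

$$l=-\tau u,\qquad(1-\tau^2)(k^2+u^2)=4 .$$

Hence $\tau<1$ and $|J|<|\kappa|\le|K|$. Also $k^2-l^2=4/(1-\tau^2)-4a^2/(1+\tau^2)>0$. Therefore

$${\rm Im}\,J>0,\qquad{\rm Im}(J\bar K)=\tau(k^2-l^2+2y_0k)>0,\qquad{\rm Re}(J\bar K)=-2\tau^2u(k+y_0).$$

Define a complex angle by $e^{i\vartheta}=e^{i\beta}(K+iJ)/(K-iJ)$. The second inequality gives ${\rm Im}\,\vartheta>0$. Furthermore,

$${\rm Re}\,\vartheta-\beta=\arg\big(|K|^2-|J|^2+2i\,{\rm Re}(J\bar K)\big).$$

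This argument lies in $(-\pi/2,\pi/2)$, and it is zero or opposite in sign to $\beta$. So $|{\rm Re}\,\vartheta|\le\pi/2$. In this half-strip ${\rm Im}\cot\vartheta<0$ and ${\rm Im}(1/\sin\vartheta)\le0$.

Let $H=B_+(K^2+J^2)$. The explicit solution and (13) give

$$Y_+=H\cos\vartheta,\qquad Z_+=-H\sin\vartheta,\qquad Y_+'=-(J+2a)Z_+-2rH .$$

Thus $GY_+-Y_+'=\mathcal RZ_+$ and, on the left, $GY_--Y_-'=\bar{\mathcal R}Z_-$, where

$$\mathcal R=J+2a-G\cot\vartheta-\frac{2r}{\sin\vartheta},\qquad {\rm Im}\,\mathcal R\ge{\rm Im}\,J>0 .$$

Now (14) forces $Z_\pm=0$. Hence $B_\pm=0$ and $h_\pm=0$. The constraint gives $\nu=0$, so $U=0$. ∎

### 4.3. Energy at fixed momentum

Let $Q(U)$ be the quadratic part of (8). It is a continuous form on the real space $X$. For compactly supported $\varepsilon$ it equals $\frac12\mu\nu^2+{\rm Re}\int\bar\varepsilon L\varepsilon$. Since $\mathcal L_\alpha(U_\beta,0)=0$, the associated bilinear form satisfies

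$$Q(U_\beta,U)=\tfrac12a_\beta\,\ell_\alpha(U). \tag{15}$$

To fix the phase, choose a nonzero $\zeta\ge0$ in $C_c^\infty(1,2)$ and set $\ell^0_\alpha(U)={\rm Im}\int\zeta\bar\psi_\alpha\varepsilon$. Then $\ell_\alpha^0(U_\theta)>0$.

**Lemma 2.** Suppose $P_\beta>0$. If $d$ is small, $\ell^0_\alpha(U)=0$ and $\ell_\alpha(U)=O(d^2)$, then $S\ge d^2/C$.

*Proof.* Completing the square on each half-line gives

$$Q=\tfrac12\mu\nu^2+\Gamma\varepsilon_1^2+G\varepsilon_2^2+\sum_\pm\int_0^\infty\big(\tfrac12D_\pm^2+\tfrac12h_\pm'^2-y'h_\pm^2\big).$$

For $c\ne0$, the relations $y''=-2yy'$ and $y'(0)/y_0=G/c^2$ turn this into

$$Q=\tfrac12\mu\nu^2+\frac{\Gamma a_\beta}{y_0}\varepsilon_1^2+\frac12\sum_\pm\int_0^\infty\Big[D_\pm^2+\Big(h_\pm'-\frac{y'}yh_\pm\Big)^2\Big].$$

So $Q\ge0$ on the hyperplane $\varepsilon_1=0$. This also holds for $c=0$, where $h_\pm(0)=0$ on the hyperplane and the last square is completed without a boundary term.

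If $a_\beta\ge0$, then $c\neq0$ and $Q\ge0$ everywhere. If $a_\beta<0$, then $Q(U_\beta)<0$ by (15). In that case a vector $U\in\ker\ell_\alpha$ with $Q(U)<0$ would span with $U_\beta$ a negative definite plane. This is impossible, since the plane meets the hyperplane. In both cases $Q\ge0$ on $\ker\ell_\alpha$.

A null vector in $\ker\ell_\alpha$ is $Q$-orthogonal to $\ker\ell_\alpha$ and, by (15), to $U_\beta$. It therefore satisfies $\nu=0$ and $L\varepsilon=0$. By Lemma 1 it is a multiple of $U_\theta$.

Suppose the lemma fails along a sequence with $d_j\to0$ and $\limsup S_j/d_j^2\le0$. After passing to a subsequence, $\alpha_j\to\alpha$ and $U_j/d_j\to U$ locally uniformly. Also $\varepsilon_j'/d_j\rightharpoonup\varepsilon'$ and $(|z_j|^2-1)/d_j\rightharpoonup2{\rm Re}(\bar\omega\varepsilon)$ in $L^2$. Thus $U\in X$ and $\ell_\alpha(U)=\ell_\alpha^0(U)=0$, while (9) gives $N(U)>0$.

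Up to $O(d^3)$, the term $\int(\frac12e-aq)$ is a positive quadratic form in $(z'/z,|z|^2-1)$, so it is weakly lower semicontinuous. The remaining terms of $S_j/d_j^2$ converge. Hence $Q(U)\le0$, which is a contradiction. ∎

### 4.4. Escape of the radiation

Choose a smooth even function $\chi$, nondecreasing in $|x|$, with $\chi=0$ for $|x|\le1$ and $\chi=1$ for $|x|\ge2$. We call $\Pi=\int\chi q$ the radiated momentum. The following statement holds for either sign of $P_\beta$. It is derived from Lemma 1 in Appendix B.

**Lemma 3.** There are $\delta_0,C>0$, independent of $t_1$, with the following property. Suppose $d_0\le\delta_0$ on $[0,t_1]$ and $\int\dot G^2\le\delta_0^2$. Then there are $C^1$ functions $\theta(t),\beta(t)$ such that, with $\alpha=(G,\beta)$,

$$\ell^0_\alpha(U)=0,\qquad P(\alpha)+\Pi=p. \tag{16}$$

The distance $d$ is comparable to $d_0$, and

$$|\beta-\beta_0|+|\ell_\alpha(U)|\le Cd^2,\qquad|\dot\theta|+|\dot\beta|\le C(d+|\dot G|), \tag{17}$$
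$$\int_0^{t_1}\big(N^2+|\dot\Pi|\big)dt\le C\Big(\sup_{[0,t_1]}d^2+\int_0^{t_1}\dot G^2dt\Big). \tag{18}$$

If the hypotheses hold for all $t_1$, then $N(t)\to0$. Indeed, $N^2$ is integrable by (18). It is also uniformly continuous, by (17) and the last remark of Appendix A.

### 4.5. Proof of the theorems

Let $\Delta=E-E(\alpha_0)$. By (3) and (17),

$$\Delta=S+O(|\beta-\beta_0|^2)=S+O(d^4). \tag{19}$$

*Theorem 1.* As long as $d_0\le\delta_0$, Lemma 2 and (9) show that $\Delta$ is comparable to $d^2$. The energy balance and (3) give

$$|\dot\Delta|=|\dot G|\,\big||\psi(0)|^2-r(\alpha_0)^2\big|\le C|\dot G|(N+\Delta).$$

Apply Gronwall's inequality with $\int|\dot G|\le V$, then the Cauchy–Schwarz inequality and (18). This yields

$$\sup d^2\le Cd(0)^2+C\|\dot G\|_2\big(\sup d+\|\dot G\|_2\big).$$

Hence $\sup d_0\le C\eta$. For small $\eta_0$ this is less than $\delta_0$, so by continuity the bound holds for all times.

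By (18), $\Pi$ converges. Since $G$ converges and $P_\beta>0$, both $\beta_0$ and, by (16), $\beta$ converge. Their limits differ by $O(\eta^2)$, by (17). Finally, $N\to0$ and the bound on $\|\varepsilon'\|_2$ give $\nu\to0$ and $\varepsilon\to0$ locally uniformly. ∎

*Theorem 2.* By (4), $P_\beta<0$ implies $a_\beta<0$ and $P_\beta-\mu a_\beta>0$. Then (15) gives

$$Q(U_\beta)>0,\qquad Q\big((\partial_\beta\psi_\alpha,0)\big)=\tfrac12a_\beta(P_\beta-\mu a_\beta)<0 .$$

The splitting $X=\mathbb RU_\beta\oplus\ker\ell_\alpha$ is $Q$-orthogonal. So some $U\in\ker\ell_\alpha$ has $Q(U)<0$. By density, after a small adjustment of $\nu$, we may take $\varepsilon$ compactly supported.

For small $\epsilon>0$ take $\psi=\psi_{\alpha_0}+\epsilon\,\varepsilon$, and choose $v=a+\epsilon\nu+O(\epsilon^2)$ so that the momentum is exactly $P(\alpha_0)$. The conserved excess energy is then $\Delta=\epsilon^2Q(U)+O(\epsilon^3)<0$. If $d_0\le\delta_0$ held for all times, (9) and (19) would give $\Delta\ge-CN(t)^2\to0$, which is a contradiction. ∎

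## 5. Summary

Within the nonlinear mean-field theory, the sign of the explicit function (4) decides the fate of every repulsive polaron with $P_\beta\ne0$. Stable polarons shed small perturbations, so no small internal oscillation persists. A slow turn-on along stable states forms a polaron at any coupling strength, with a velocity error of at most order $1/T$.

We have not treated the turning points $P_\beta=0$, supersonic injection, or large sudden quenches. The soliton emission and backscattering reported in [6,7] thus remain numerical findings. Quantum corrections to (1) are also outside the present analysis.

## Appendix A. Existence of the dynamics

We seek solutions with $\psi(t)-\psi^{\rm in}$ locally bounded in time with values in $H^1$, where $\psi^{\rm in}$ is the initial field. For two such solutions with difference $u$, equation (2) gives

$$\mu(v_1-v_2)=-{\rm Im}\int\bar u\,(\psi_1'+\psi_2'). \tag{A1}$$

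The linear part of (1) is symmetric. Hence $\frac d{dt}\|u\|_2^2\le C\|u\|_2^2$, which proves uniqueness.

For existence, replace $\delta$ by a nonnegative mollifier $\delta^{(j)}$ supported in $|x|\le1/j$. In the laboratory frame the problem is then a Schrödinger equation coupled to Newton's equation, with a nonlinearity that is locally Lipschitz on $(\psi^{\rm in}+H^1)\times\mathbb R^2$. The usual contraction argument gives solutions that conserve momentum and satisfy $\dot E=\dot G\int\delta^{(j)}|\psi|^2$. Since $\|\psi\|_\infty^2\le C(1+E)$, the energy is bounded on bounded time intervals.

Pair the equation with $u=\psi-\psi^{\rm in}$. Gronwall's inequality bounds $u$ in $H^1$, and hence $\partial_tu$ in $H^{-1}$, uniformly in $j$. Pairing with $\chi(x/R)^2u$ gives

$$\tfrac d{dt}\|\chi(\cdot/R)u\|_2^2\le C\|\chi(\cdot/R)u\|_2^2+o(1)\qquad(R\to\infty),$$

again uniformly in $j$. A subsequence therefore converges in $C_t(L^2\cap L^\infty)$, and the velocities converge by (A1).

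The limit solves (1) and obeys $E(t)\le E(0)+\int_0^t\dot G|\psi(0)|^2$. Solving backwards and using uniqueness gives equality. It follows that $\|\psi'\|_2$ is continuous in time, and hence that $u\in C_tH^1$.

If $E$ and $G$ stay bounded, interpolation between $H^{-1}$ and $H^1$ gives $\|\psi(t)-\psi(t')\|_2\le C|t-t'|^{1/2}$ for $|t-t'|\le1$. Then $v$ is uniformly continuous in time, and so is $\psi$ in $L^\infty$.

## Appendix B. Proof of Lemma 3

For $A\ge A_0$, where $A_0\ge\max(3,2/b_0)$ is fixed below, define

$$W_A=N^2+\int \exp(-|x|/A)\,e\,dx,\qquad W=W_{A_0}\le W_A\le Cd^2 .$$

### B.1. Choice of parameters

Note that $z=\psi-e^{i\theta}\tilde\psi$. The derivatives of $\Pi$ with respect to $\theta$ and $\beta$ are therefore $O(d)$. Up to $O(d)$, the Jacobian of (16) is triangular, with diagonal entries $-\int\zeta|\psi_\alpha|^2$ and $P_\beta$.

The implicit function theorem gives a locally unique solution with $d\le Cd_0$. It satisfies $|\beta-\beta_0|\le C|\Pi|\le Cd^2$, so also $d_0\le Cd$. By (7),

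$$|\ell_\alpha(U)|=\Big|\int(1-\chi)q+[\Xi]\Big|\le CW. \tag{B1}$$

Let $\mathfrak m=|\nu|+|\dot\theta|+|\dot\beta|+|\dot G|$. Subtracting the stationary equation from (1) gives, for $x\ne0$,

$$i\partial_tz=-\tfrac12z''+ivz'+(|z|^2-1)z+F,\qquad|F|\le Ce^{-b_0|x|}(|\varepsilon|+\mathfrak m).$$

Put $\varrho=|z|^2$ and $u={\rm Im}(z'/z)$. Let $\varphi$ be smooth, bounded together with its derivatives, and zero near the origin. The continuity and Euler equations give

$$\frac d{dt}\int\varphi q=\int\varphi'\mathcal F-\frac14\int\varphi'''(\varrho-1-\ln\varrho)+O\Big(\int(|\varphi|+|\varphi'|)\sqrt e\,|F|\Big), \tag{B2}$$
$$\mathcal F=(\varrho-\tfrac12)u^2+\tfrac12(\varrho-1)^2-v(\varrho-1)u+\frac{2\varrho+1}{8\varrho^2}\varrho'^2 .$$

At finite energy, (B2) is justified by mollifying $z$ in $x$, since the resulting error in $F$ tends to zero in $L^2$. With $\theta,\beta$ frozen, the same computation shows that $\Pi$ is $C^1$ in time. The solution of (16) is therefore $C^1$.

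Differentiate (16), using (10) and (B2) with $\varphi=\chi$. This gives

$$|\dot\theta|\le C(N+|\dot\beta|+|\dot G|),\qquad|\dot\beta|\le C(|\dot G|+|\dot\Pi|),\qquad|\dot\Pi|\le C(W+\mathfrak m\sqrt W).$$

Since $W$ is small, we conclude that

$$\mathfrak m\le C(N+|\dot G|+W),\qquad|\dot\beta|\le C(|\dot G|+W),\qquad|\dot\Pi|\le C(W+\dot G^2). \tag{B3}$$

This proves (17). It remains to bound $\int W\,dt$.

### B.2. Virial inequality

The speed $|v|$ stays below a constant less than one, and $\varrho$ is close to one. Hence $\mathcal F\ge e/C$. In (B2) take $\varphi$ odd with $\varphi'=\chi e^{-|x|/A}$.

For $|x|\ge2$ we have $\varphi'''=\varphi'/A^2$, so the $\varphi'''$ term is absorbed if $A_0$ is large. For $|x|\le2$ that term is $O(N^2)$. Monotonicity of $\chi$ gives $\varphi^2\le x^2e^{|x|/A}\varphi'$. Young's inequality then bounds the last term of (B2) by a small multiple of $\int\varphi'e$ plus $C(N^2+\mathfrak m^2)$. Therefore

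$$\int\varphi'e\le C\frac d{dt}\int\varphi q+C(N^2+\mathfrak m^2),\qquad\Big|\int\varphi q\Big|\le CAd^2, \tag{B4}$$

with $C$ independent of $A$.

Near the impurity write $i\partial_t\varepsilon=-\frac12\varepsilon''+iv\varepsilon'+G\delta\varepsilon+F_1$, where $\|F_1\|_{L^2(-3,3)}\le C(N+\mathfrak m)$. Take $\phi\in C_c^\infty(-3,3)$ with $\phi=x$ on $[-2,2]$. Then

$$\frac d{dt}\int\phi\,{\rm Im}(\bar\varepsilon\varepsilon')=\int\phi'\big(|\varepsilon'|^2-v\,{\rm Im}(\bar\varepsilon\varepsilon')\big)-\frac14\int\phi'''|\varepsilon|^2+G|\varepsilon(0)|^2+{\rm Re}\int\bar F_1(2\phi\varepsilon'+\phi'\varepsilon).$$

This too follows by mollification. The additional term, which pairs $\phi\delta^{(j)}$ with the mollified $\varepsilon'$, vanishes in the limit because $\|\phi\delta^{(j)}\|_2\to0$.

The identity bounds $\int_{|x|\le2}|\varepsilon'|^2$ by a time derivative plus $C\int_{2\le|x|\le3}|\varepsilon'|^2+C(N^2+\mathfrak m^2)$. Combine it with (B4) and (B3), and absorb $W^2\le C\delta_0^2W_A$. We obtain

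$$\int_0^{t_1}W_A\,dt\le C_1\int_0^{t_1}(N^2+\dot G^2)\,dt+CA\sup d^2, \tag{B5}$$

with $C_1$ independent of $A$.

### B.3. Estimate at fixed frequency

Define

$$\|U\|_A^2=N^2+\int e^{-|x|/A}|\varepsilon'|^2+\int_{-A}^A|{\rm Re}(\bar\psi_\alpha\varepsilon)|^2 .$$

We claim that for every $\Lambda>0$ there is $A\ge A_0$ such that

$$\Lambda N^2\le\|U\|_A^2+A\Big(\|\lambda\varepsilon-\mathcal L_\alpha(U,\sigma)\|^2_{H^{-1}(-A,A)}+|\ell_\alpha(U)|^2+|\ell_\alpha^0(U)|^2\Big) \tag{B6}$$

for all $\alpha$, all $\lambda\in i\mathbb R$, and all complexified $U,\sigma$.

Otherwise there is a sequence with $A_j\to\infty$, $N_j=1$ and $\|U_j\|_{A_j}^2\le\Lambda$, along which the three terms in parentheses tend to zero. The norm bound gives $|\varepsilon_j(x)|^2\le C(1+|x|)e^{b_0|x|/2}$. A subsequence therefore has $\alpha_j\to\alpha$ and converges locally to some $U\in X$, with $N(U)=1$ and $\ell_\alpha(U)=\ell^0_\alpha(U)=0$.

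If $\lambda_j$ is bounded, the equation shows that $\sigma_j$ is bounded too. The limit then satisfies the hypotheses of Lemma 1, and $\ell_\alpha^0(U)=0$ gives $U=0$.

If $|\lambda_j|\to\infty$, dividing the equation by $\lambda_j$ shows that $\varepsilon$ is a multiple of $i\psi_\alpha$. The two constraints again give $U=0$. Both cases contradict $N(U)=1$.

### B.4. Localization in time

Choose smooth functions $\Theta_j(t)$ with $\sum\Theta_j^2=1$ and $|\dot\Theta_j|\le C/t_w$, supported in intervals of length $2t_w$ that overlap at most twice. On each interval contained in $[0,t_1]$, freeze $\alpha$ at its midpoint value $\alpha_j$. By (B3), on that interval

$$d+|\alpha-\alpha_j|\le\delta_*:=C\big(\delta_0+\sqrt{t_w}\,\delta_0+t_w\delta_0^2\big).$$

On $(-A,A)$ we have $\|\varepsilon\|_{H^1}\le C_A\sqrt{W_A}\le C_A\delta_*$. Equations (10), (16), (B1) and (B3) then give

$$\|\partial_t(\Theta_j\varepsilon)-\mathcal L_{\alpha_j}(\Theta_jU,\Theta_j\dot\theta)\|_{H^{-1}(-A,A)}+|\ell_{\alpha_j}(\Theta_jU)|+|\ell^0_{\alpha_j}(\Theta_jU)|\le C_A\big[(t_w^{-1}+\delta_*)\sqrt{W_A}+|\dot G|\big].$$

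We also have the identity $2{\rm Re}(\bar\psi_\alpha\varepsilon)=|z|^2-1-|\varepsilon|^2+2{\rm Re}(\bar\varepsilon\tilde\psi)$. It shows that the frozen norm satisfies $\|U\|_A^2\le(C_2+C_A\delta_*^2)W_A$, with $C_2$ independent of $A$.

Apply (B6) to the Fourier transform in time of $\Theta_j(U,\dot\theta)$, use Plancherel's theorem, and sum over $j$. The omitted end intervals have total length at most $4t_w$. Thus

$$\Lambda\int_0^{t_1} N^2\le\big[C_2+C_A(t_w^{-1}+\delta_*)^2\big]\int_0^{t_1} W_A+C_A\int_0^{t_1}\dot G^2+C\Lambda t_w\sup d^2 .$$

Choose $\Lambda=2C_1(C_2+1)$, which fixes $A$. Next take $t_w$ large, and finally $\delta_0$ small, so that the bracket is at most $C_2+1$. Substitution into (B5) gives

$$\int_0^{t_1} W_A\,dt\le C\Big(\sup d^2+\int_0^{t_1}\dot G^2dt\Big).$$

Together with (B3), this proves (18). ∎

## Appendix C. Sound emitted during a slow turn-on

We derive the outgoing waves, which appear in the effective theory of [3], and from them the lower bound in (6).

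Since $P(G,\pm\pi/2)=\pm\pi$ for all $G>0$, uniqueness of the continuation keeps the adiabatic path in $|\beta_0|<\pi/2$. So $r$ is bounded below, and for large $T$ so is $|\psi|$. The fields $\rho=|\psi|^2$ and $u={\rm Im}(\psi'/\psi)$ then satisfy, as distributions on the whole line,

$$\partial_t\rho+[\rho(u-v)]'=0,\qquad \partial_tu+\big[\tfrac12u^2-vu+\rho-\tfrac14(\ln\rho)''-\tfrac18(\ln\rho)'^2+G\delta\big]'=0 .$$

Let $\hat\rho,\hat u$ be their deviations from the stationary profiles at $\alpha_0(t)$. By Theorem 1,

$$\|\hat\rho\|_{H^1}+\|\hat u\|_2+|v-a(\alpha_0)|\le Cd_0\le CT^{-1/2}.$$

In the slow variables $\tau=t/T$ and $\xi=x/T$, the functions $T(\hat\rho\pm\hat u)$ are therefore bounded in $L^\infty_\tau L^2_\xi$. Let $n_\pm$ be weak limits.

Subtract the stationary fluxes, which are constant in $x$. What remains is $\hat u-a\hat\rho$ and $\hat\rho-a\hat u$, up to constants and three kinds of error. These are terms of size $O(T^{-1/2})$ in $L^1_x$, terms of size $O(T^{-1})$ in $L^2_x$, and the second derivative of a function of size $O(T^{-1/2})$ in $L^2_x$. All three vanish as distributions after rescaling. Hence

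$$\partial_\tau n_\pm+(\pm1-a)\,\partial_\xi n_\pm=\partial_\tau(\mathcal N\pm\Phi)\,\delta(\xi),\qquad n_\pm|_{\tau=0}=0 .$$

Here $\mathcal N=2(b-y_0)$ is the depletion and $\Phi=2(\beta_0-\arcsin a)$ is the phase drop, both evaluated along the path. Integration along characteristics gives

$$\|n_\pm(\tau)\|_2^2=\int_0^\tau\frac{[\partial_\tau(\mathcal N\pm\Phi)]^2}{1\mp a}\,d\tau .$$

The depletion grows from zero to a positive value, so $n_+$ and $n_-$ cannot both vanish. Weak lower semicontinuity gives $\liminf_{T\to\infty}T\sup_td_0^2>0$. Since $\Delta$ is comparable to $d_0^2$, the lower bound in (6) follows. ∎
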